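\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{Thm}{Theorem}
\newtheorem{Cor}{Corollary}
\newtheorem{Lem}{Lemma}
\newtheorem{Prop}{Proposition}
\theoremstyle{remark}
\newtheorem{Rem}{Remark}
\newtheorem{Def}{Definition}

\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\gr}{\operatorname{gr}}
\renewcommand{\O}{{\mathcal O}}
\newcommand{\A}{{\mathcal A}}
\newcommand{\B}{{\mathcal B}}
\newcommand{\K}{{\mathcal K}}
\newcommand{\F}{{\mathcal F}}
\newcommand{\T}{{\mathcal T}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\m}{{\mathfrak m}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fb}{{\mathfrak b}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Zet}{{\mathbb Z}}
\newcommand{\Yt}{{\widetilde Y}}
\newcommand{\To}{\longrightarrow}

\begin{document}
\title[The localization conjecture]{On the Bondal--Orlov localization
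conjecture for log canonical singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a local criterion for the direct image under a proper morphism to
be a Verdier localization of bounded derived categories of coherent
sheaves. It rests on a computation of morphisms through the kernel of the
direct image. We use the criterion to prove the localization conjecture of
A.~Bondal and D.~Orlov for rational log canonical singularities of any
dimension (in particular, for log terminal and for rational Gorenstein
singularities), and for all threefolds with rational singularities.
\end{abstract}
\maketitle

\section{Introduction}

The derived category of a singular variety was compared with that of its
resolution by A.~Bondal and D.~Orlov in \cite{BO}; see also \cite{Ef},
\cite{MS} for later accounts of the problem they raised.

Their localization conjecture is the following. Let $X$ be a variety with
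rational singularities over an algebraically closed field of
characteristic zero, and let $\pi:Y\to X$ be a resolution. Write $D(X)$,
$D(Y)$ for the bounded derived categories of coherent sheaves, and
$\K\subset D(Y)$ for the kernel of the derived direct image $\pi_*$. The
conjecture predicts that the induced functor
\begin{equation}\label{eq}
D(Y)/\K\To D(X)
\end{equation}
is an equivalence. In this paper \emph{we prove the conjecture when $X$ is
of log canonical type, in any dimension, and when $\dim X\le3$}
(Theorem~\ref{BOthm}). Here $X$ is of log canonical type if locally it
admits a boundary $\Delta$ making $(X,\Delta)$ log canonical. This covers
all klt singularities and all rational Gorenstein singularities, and hence
all crepant resolutions.

The earlier results known to us are as follows. A.~Efimov \cite{Ef} treated
blow-ups for which $\pi_*$ sends the powers of the exceptional ideal to the
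powers of the ideal of a smooth center. This includes cones over
projectively normal smooth Fano varieties; see also \cite{KS} for nodal
varieties. The conjecture was proved for fibers of dimension at most one in
\cite{BKS}, and for quotient singularities in \cite{PS}. For arbitrary
rational singularities, M.~Mauri and E.~Shinder \cite{MS} showed that the
image of $\pi_*$ generates $D(X)$ as a triangulated category.

The difficulty is that the left adjoint $\pi^*$ does not preserve bounded
complexes. R.~Bezrukavnikov and L.~Positselski \cite{BP} dealt with a
missing adjoint in their study of semi-infinite cohomology. They introduced
the group of morphisms from one object to another \emph{through} a
subcategory, which measures the difference between a triangulated category
and its quotient. They computed it by means of a ``concave'' resolution,
whose grading grows with the homological degree, so that only a finite part
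of it matters in any given question.

We apply this method to morphisms through $\K$. Let $k$ be the residue
field of a point of $X$. Given a suitable filtration of $\O_Y$, a concave
free resolution of $k$ produces bounded complexes $G_n$ on $Y$ such that
$$
\pi_*G_n\cong k,\qquad
\varinjlim\Hom(G_n,G)\cong\Hom(k,\pi_*G)
$$
for all $G$ supported on the fiber. The condition on the filtration is
modeled on that of \cite[Theorem 8.22]{Ef}. However, the filtration need
not be adic, and it is needed only over one local ring at a time, with no
assumption on the nearby singularities. This freedom allows us to obtain it
from the minimal model program.

\medskip

We do not settle the conjecture in full. Rational singularities which are
not of log canonical type, and over which the resolution has fibers of
dimension at least three, are not covered by our argument.

\medskip

Section \ref{through} recalls morphisms through a subcategory and applies
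them to the kernel of $\pi_*$. Section \ref{local} treats schemes over a
local ring. In section \ref{main} we pass from local rings to arbitrary
Noetherian schemes; up to that point no assumption on the characteristic is
made. In section \ref{lc} we construct the filtration for log canonical
singularities and deduce the conjecture.

\section{Morphisms through the kernel}\label{through}

\subsection{Generalities}
Let $\B$ be a thick subcategory of an essentially small triangulated
category $\A$. Following \cite[\S2]{BP}, for $M,G\in\A$ consider diagrams
$M\to B\to G$ with $B\in\B$, up to the equivalence relation generated by
morphisms of the middle terms compatible with both arrows. The equivalence
classes form an abelian group, which we denote by $\Hom_{[\B]}(M,G)$. By
\cite[Proposition 2]{BP} there is a natural long exact sequence
\begin{equation}\label{les}
\Hom_{[\B]}(M,G)\to\Hom_\A(M,G)\to\Hom_{\A/\B}(M,G)\to\Hom_{[\B]}(M,G[1]).
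\end{equation}
In particular, a morphism vanishes in $\A/\B$ if and only if it factors
through an object of $\B$.

\begin{Lem}\label{vanish}
Let $M_1\leftarrow M_2\leftarrow\cdots$ be objects of $\A$ such that
$\varinjlim\Hom(M_n,B)=0$ for all $B\in\B$. Then for every $G\in\A$
$$
\varinjlim\Hom_{[\B]}(M_n,G)=0,\qquad
\varinjlim\Hom_\A(M_n,G)\cong\varinjlim\Hom_{\A/\B}(M_n,G).
$$
\end{Lem}

\begin{proof}
The first arrow of a diagram $M_n\to B\to G$ becomes zero on $M_{n'}$ for
some $n'\ge n$. The resulting diagram is equivalent to $M_{n'}\to0\to G$.
This proves the first formula, and the second follows from \eqref{les}.
\end{proof}

\subsection{Pro-representability for complexes with support}
All schemes below are Noetherian and separated. We write $D(Y)$ and
$D^-(Y)$ for the bounded and the bounded above derived categories of
coherent sheaves. The next Lemma is a form of \cite[Example 1]{BP}, which
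goes back to Deligne's appendix to \cite{H}.

\begin{Lem}\label{pro}
Let $J\subset\O_Y$ be an ideal sheaf, $C$ a bounded above complex of
coherent sheaves, and $C_1\supset C_2\supset\cdots$ subcomplexes of $C$.
Assume that for all $i$ and $j$ we have $C_n^i\subset J^jC^i$ for $n\gg0$.
If the cohomology of $G\in D(Y)$ is supported on the zero set of $J$, then
$$
\varinjlim\Hom(C/C_n,G)\cong\Hom(C,G).
$$
\end{Lem}

\begin{proof}
Choose a bounded below resolution of $G$ by injective quasi-coherent
sheaves, and let $I$ be its subcomplex of sections annihilated by a power
of $J$. Then $I$ is again an injective resolution of $G$. Each term of the
complex $\Hom^\bullet(C,I)$ is a finite product of groups $\Hom(C^i,I^l)$.
Any map $C^i\to I^l$ kills $J^jC^i$ for some $j$. Hence
$\Hom^\bullet(C,I)=\varinjlim\Hom^\bullet(C/C_n,I)$, and we pass to
cohomology.
\end{proof}

\subsection{Admissible subsets}
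From now on $\pi:Y\to X$ is a proper morphism, $\pi_*$ and $\pi^*$ are the
derived functors, and {\it we assume that $\O_X\to\pi_*\O_Y$ is an
isomorphism.} Let $\K\subset D(Y)$ and $\K^-\subset D^-(Y)$ be the kernels
of $\pi_*$. By the projection formula $\pi_*\pi^*$ is the identity of
$D^-(X)$. So each $M\in D^-(Y)$ fits into a distinguished triangle
\begin{equation}\label{tri}
\pi^*\pi_*M\To M\To N_M,\qquad N_M\in\K^-.
\end{equation}
For a closed subset $Z\subset X$ let $D_Z(X)\subset D(X)$ and
$D_Z(Y)\subset D(Y)$ consist of the complexes with cohomology supported on
$Z$ and on $\pi^{-1}(Z)$, respectively. Put $\K_Z=\K\cap D_Z(Y)$.

\begin{Def}
A closed subset $Z\subset X$ is {\it admissible} if the following holds.

(A) For $N\in\K^-$ and $G\in D_Z(Y)$ the map
$\Hom_{[\K_Z]}(N,G)\to\Hom(N,G)$ is onto. In other words, every morphism
$N\to G$ factors through an object of $\K_Z$.

(B) Every object of $D_Z(X)$ is isomorphic to $\pi_*G$ for some
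$G\in D_Z(Y)$.

For a point $x\in X$ put $Y_x=Y\times_X\Spec\O_{X,x}$. We call $x$
{\it locally admissible} if the closed point of $\Spec\O_{X,x}$ is
admissible for the morphism $Y_x\to\Spec\O_{X,x}$.
\end{Def}

The next statement is a variant of Verdier's criterion for a functor
between quotient categories to be fully faithful.

\begin{Prop}\label{ff}
Suppose that $Z$ satisfies (A). Then for $M\in D^-(Y)$ and $G\in D_Z(Y)$
the functor $\pi_*$ induces a bijection
$$
\Hom_{D^-(Y)/\K_Z}(M,G)\cong\Hom(\pi_*M,\pi_*G).
$$
In particular, $D_Z(Y)/\K_Z\to D_Z(X)$ is fully faithful. It is an
equivalence if $Z$ is admissible.
\end{Prop}

\begin{proof}
A morphism from $M$ to $G$ in $D^-(Y)/\K_Z$ is a fraction
$M\to G'\leftarrow G$ whose denominator has cone in $\K_Z$. Thus
$G'\in D_Z(Y)$, and it follows that $D_Z(Y)/\K_Z$ is a full subcategory of
$D^-(Y)/\K_Z$.

If $M\in\K^-$, the numerator of such a fraction factors through $\K_Z$ by
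(A), so the fraction is zero. By \eqref{tri} we may therefore replace an
arbitrary $M$ by $\pi^*\pi_*M$. This object has no nonzero morphisms to
$\K_Z$. Lemma \ref{vanish}, applied to a constant system, identifies its
morphisms to $G$ in the quotient with
$\Hom(\pi^*\pi_*M,G)=\Hom(\pi_*M,\pi_*G)$.
\end{proof}

\begin{Lem}\label{descent}
Assume that $Y$ is regular of finite dimension, and let $g:\Yt\to Y$ be a
proper morphism with $g_*\O_\Yt=\O_Y$. If $Z$ is admissible for $\pi g$,
then it is admissible for $\pi$.
\end{Lem}

\begin{proof}
Condition (B) is clear. Let $N\to G$ be as in (A). We have
$(\pi g)_*g^*N=\pi_*N=0$, and $g^*G\in D_Z(\Yt)$ because $G$ is perfect. So
$g^*N\to g^*G$ factors through some $K\in D_Z(\Yt)$ with $(\pi g)_*K=0$.
Applying $g_*$, we factor $N\to G$ through $g_*K\in\K_Z$.
\end{proof}

\section{Schemes over a local ring}\label{local}

In this section $X=\Spec R$, where $R$ is local with maximal ideal $\m$ and
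residue field $k$. The subscript $0$ stands for the closed point, so we
have categories $D_0(X)$, $D_0(Y)$ and $\K_0$.

\begin{Lem}\label{koszul}
It is enough to check (A) for the closed point in the case when the
cohomology of $N$ is supported on the closed fiber.
\end{Lem}

\begin{proof}
An element $a\in\m$ acts nilpotently on any $G\in D_0(Y)$. Hence a morphism
$N\to G$ factors through the cone of $a^j:N\to N$ for some $j$. This cone
lies in $\K^-$, and its support is contained both in that of $N$ and in the
zero set of $a$. Repeat this for each member of a finite set of generators
of $\m$.
\end{proof}

\subsection{The set-up}\label{setup}
By an {\it acyclic filtration} we mean a chain of ideal sheaves
$\O_Y=\F^0\supset\F^1\supset\cdots$ with $\F^i\F^j\subset\F^{i+j}$ and with
the following properties, where $\fa_n=H^0(Y,\F^n)\subset R$.

(1) $H^i(Y,\F^n)=0$ for all $i>0$ and $n\ge0$.

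(2) $\fa_1=\m$, and the $R$-algebra $\bigoplus_{n\ge0}\fa_n$ is finitely
generated.

(3) For each $j$ we have $\F^n\subset\m^j\O_Y$ for $n\gg0$.

\noindent
We put $\F^n=\O_Y$ and $\fa_n=R$ for $n<0$. Then
$\fa_i\F^j\subset\F^{i+j}$ for all $i,j\in\Zet$. In particular,
$\m^n\O_Y\subset\F^n$ for $n\ge 0$.

\subsection{A concave resolution}

\begin{Lem}\label{concave}
Suppose that $Y$ has an acyclic filtration. Then there are objects
$G_1\leftarrow G_2\leftarrow\cdots$ of $D_0(Y)$ and compatible morphisms
$\pi^*k\to G_n$ such that

i) the induced maps $k\to\pi_*G_n$ are isomorphisms;

ii) $\varinjlim\Hom(G_n,G)\cong\Hom(\pi^*k,G)$ for all $G\in D_0(Y)$.
\end{Lem}

\begin{proof}
Consider the graded ring $\cR=\bigoplus_{n\in\Zet}\fa_n$, and let
$u\in\cR_{-1}$ be the element $1\in\fa_{-1}$. By (2), $\cR$ is Noetherian.
It has a unique maximal homogeneous ideal
$\m\oplus\bigoplus_{n\ne0}\cR_n$. The quotient
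$\gr R=\cR/u\cR=\bigoplus_{n\ge0}\fa_n/\fa_{n+1}$ is nonnegatively graded,
with $k$ in degree zero.

Let $\cP$ be the minimal graded free resolution of the $\cR$-module
$$
k[u]=\bigoplus_{n\in\Zet}\fa_n/(\fa_n\cap\m).
$$
Its terms $\cP_i=\bigoplus_\alpha\cR(-a_{i\alpha})$ have finite rank. The
element $u$ is a nonzerodivisor on $\cR$ and on $k[u]$. So $\cP/u\cP$ is
the minimal graded free resolution of $k$ over $\gr R$, and therefore
\begin{equation}\label{growth}
a_{i\alpha}\ge i.
\end{equation}
The entry of the differential from a generator of degree $b$ to a generator
of degree $a$ is an element of $\fa_{b-a}\subset R$.

The component $\cP^{(n)}$ of degree $n$ is a complex of $R$-modules with
terms $\bigoplus_\alpha\fa_{n-a_{i\alpha}}$. It resolves the component of
degree $n$ of $k[u]$. Thus $\cP^{(0)}$ is a free resolution of $k$ over
$R$, and $\cP^{(n)}$ is exact for $n\ge1$.

The complex $C=\cP^{(0)}\otimes_R\O_Y$ represents $\pi^*k$. For $n\ge1$ the
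subsheaves
$$
C_n^{-i}=\bigoplus_\alpha\F^{\,n-a_{i\alpha}}\ \subset\
\bigoplus_\alpha\O_Y=C^{-i}
$$
form a subcomplex, since $\fa_{b-a}\F^{n-b}\subset\F^{n-a}$. Put
$G_n=C/C_n$. By \eqref{growth} we have $G_n^{-i}=0$ for $i\ge n$, and all
terms of $G_n$ are killed by $\m^n$. Hence $G_n\in D_0(Y)$.

The functor $H^0(Y,-)$ has finite cohomological dimension, and by (1) the
terms of $C_n$ are acyclic for it. So $\pi_*C_n$ is represented by
$\cP^{(n)}$, which is exact. This proves (i). By (3), Lemma \ref{pro}
applies with $J=\m\O_Y$ and gives (ii).
\end{proof}

\subsection{Computation of the quotient category}

\begin{Prop}\label{filtered}
If $Y$ has an acyclic filtration, then the closed point is admissible.
\end{Prop}

\begin{proof}
Put $\mathcal C=D_0(Y)/\K_0$. We first show that
$\pi_*:\mathcal C\to D_0(X)$ is an equivalence.

By Lemma \ref{concave}(ii) and adjunction,
$\varinjlim\Hom(G_n,G)\cong\Hom(k,\pi_*G)$ for $G\in D_0(Y)$. This group
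vanishes for $G\in\K_0$. So by Lemma \ref{vanish} the morphisms from $G_n$
to $G$ through $\K_0$ disappear in the limit, and
$$
\varinjlim\Hom_{\mathcal C}(G_n,G)\cong\varinjlim\Hom(G_n,G)
\cong\Hom(k,\pi_*G).
$$
By Lemma \ref{concave}(i), the maps $G_{n+1}\to G_n$ are invertible in
$\mathcal C$. We conclude that $\pi_*$ maps $\Hom_{\mathcal C}(G_1,G)$
bijectively onto $\Hom(\pi_*G_1,\pi_*G)$.

Let $\mathcal C'\subset\mathcal C$ consist of the objects $M$ such that
$\pi_*$ is bijective on $\Hom_{\mathcal C}(M,G)$ for all $G$. This is a
triangulated subcategory containing $G_1$. Its essential image is a full
triangulated subcategory of $D_0(X)$ containing $k$, so it is all of
$D_0(X)$. Given $G\in\mathcal C$, choose $M\in\mathcal C'$ and an
isomorphism $\pi_*M\cong\pi_*G$. It lifts to a morphism $M\to G$ in
$\mathcal C$. The cone of this morphism has zero direct image, so it is
zero in $\mathcal C$. Thus $\mathcal C'=\mathcal C$. This proves the
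equivalence, and in particular (B).

Now let $N\to G$ be as in (A). By Lemma \ref{koszul} we may assume that $N$
is supported on the closed fiber. For large $m$ the morphism factors
through $M=\tau_{\ge-m}N\in D_0(Y)$. Since $\pi_*N=0$, we have
$\pi_*M\cong\pi_*(\tau_{<-m}N)[1]$. This complex lies in degrees less than
$d-m$, where $d$ is the cohomological dimension of $\pi_*$. Hence
$\Hom(\pi_*M,\pi_*G)=0$ for large $m$. By the first part of the proof
$M\to G$ vanishes in $\mathcal C$, so it factors through $\K_0$.
\end{proof}

\begin{Rem}
Put $K_n=\ker(G_n\to G_1)[1]\in\K_0$. The proof shows that the system
$(K_n)$ pro-represents the functor $\Hom(G_1,-)$ on $\K_0$. Thus
$\Hom_{[\K_0]}(G_1,G)=\varinjlim\Hom(K_n,G)$ by \cite[Proposition 1]{BP}.
This is the counterpart of the description of semi-infinite cohomology in
\cite[\S5]{BP}.
\end{Rem}

\subsection{The case of fibers of dimension at most two}
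Here no filtration is needed. We use a torsion pair similar to those which
define perverse coherent sheaves for one-dimensional fibers in \cite{Br},
\cite{VdB}.

\begin{Prop}\label{two}
If the closed fiber has dimension at most two, then the closed point is
admissible.
\end{Prop}

\begin{proof}
By the theorem on formal functions, coherent sheaves on $Y$ have no
cohomology in degrees above two. So the class of coherent sheaves with
$H^2=0$ is closed under quotients and extensions. Every coherent sheaf
$\cH$ therefore has a largest subsheaf $t(\cH)$ in this class, and
$\cH/t(\cH)$ has no nonzero subsheaf in the class. Since $\O_Y$ belongs to
the class, $H^0(Y,\cH/t(\cH))=0$.

Let $N\in D^-(Y)$ be supported on the closed fiber, and let $m\in\Zet$.
There is a distinguished triangle $N'\to N\to M$ such that the cohomology
sheaves of $N'$ are $\cH^i(N)$ for $i<-m$, the sheaf $t(\cH^{-m}(N))$ for
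$i=-m$, and zero for $i>-m$. Then $M\in D_0(Y)$. By the previous paragraph,
$\pi_*N'$ lies in degrees $\le1-m$, and $\pi_*M$ lies in degrees $\ge1-m$.
The long exact sequence of cohomology now shows that $\pi_*N\to\pi_*M$ is
an isomorphism whenever $\pi_*N$ has no cohomology in degrees $\le1-m$.

Taking $N=\pi^*F$ with $F\in D_0(X)$ and $m\gg0$, we get (B). If
$N\in\K^-$, then $M\in\K_0$, and a given morphism from $N$ to a bounded
complex factors through $M$ for $m\gg0$. In view of Lemma \ref{koszul},
this is (A).
\end{proof}

\section{Main result}\label{main}

\begin{Thm}\label{general}
Let $\pi:Y\to X$ be a proper morphism of Noetherian separated schemes with
$\pi_*\O_Y=\O_X$. If every point of $X$ is locally admissible, then
\eqref{eq} is an equivalence. In particular, this is so if for each
$x\in X$ either $\dim\pi^{-1}(x)\le2$, or $Y_x$ has an acyclic filtration.
\end{Thm}

The Theorem is obtained by Noetherian induction from the following

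\begin{Prop}\label{step}
Let $Z\subset X$ be closed, and let $x$ be the generic point of an
irreducible component of $Z$. If $x$ is locally admissible and every closed
subset $Z'\subsetneq Z$ is admissible, then $Z$ is admissible.
\end{Prop}

\begin{proof}
We denote restriction to $Y_x$ or to $\Spec\O_{X,x}$ by the subscript $x$.
It commutes with $\pi_*$. The restriction functors
\begin{equation}\label{restr}
D_Z(Y)\to D_0(Y_x),\qquad D_Z(X)\to D_0(\Spec\O_{X,x})
\end{equation}
are Verdier localizations. Indeed, each of these four categories is the
bounded derived category of the abelian category of coherent sheaves with
the given support. On the abelian categories the restriction is a Serre
quotient functor, so \cite[Theorem 3.2]{Mi} applies.

Let us prove (A). Take $f:N\to G$ with $N\in\K^-$ and $G\in D_Z(Y)$.
Represent $N$ by a bounded above complex $C$ of coherent sheaves, let $J$
be the ideal of $\pi^{-1}(Z)$, and put
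$$
N_n=C/(J^nC+\tau_{\le-n}C)\in D_Z(Y).
$$
By Lemma \ref{pro}, $f$ comes from compatible morphisms $f_n:N_n\to G$,
defined for large $n$. Since $x$ is locally admissible, $f_x$ factors
through some $K\in D_0(Y_x)$ with $\pi_*K=0$. Apply Lemma \ref{pro} on
$Y_x$, first to the target $K$ and then to the target $G_x$. We see that
$(f_n)_x$ factors through $K$ for large $n$.

Let $\T\subset D_Z(Y)$ be the thick subcategory of objects $L$ with
$(\pi_*L)_x=0$. By \eqref{restr}, $D_Z(Y)/\T$ is the quotient of $D_0(Y_x)$
by the kernel of the direct image. So $f_n$ vanishes in $D_Z(Y)/\T$.
Therefore $f$ factors as
$$
N\To L\To G,\qquad L\in\T.
$$
The support $Z'$ of $\pi_*L$ is a proper closed subset of $Z$, hence it is
admissible. By (B) for $Z'$ there is $L''\in D_{Z'}(Y)$ with
$\pi_*L\cong\pi_*L''$. By Proposition \ref{ff} this isomorphism comes from
a fraction $L\to L'\leftarrow L''$ with $L'\in D_{Z'}(Y)$. The cone of
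$L\to L'$ has zero direct image, so it lies in $\K_Z$.

By (A) for $Z'$, the composite $N\to L\to L'$ factors through
$\K_{Z'}\subset\K_Z$. Since $L\to L'$ is invertible in $D^-(Y)/\K_Z$, the
morphism $N\to L$ vanishes in this quotient. Then so does $f$, which proves
(A).

We turn to (B). By (A) and Proposition \ref{ff}, the essential image
$\mathcal I$ of $D_Z(Y)$ is a triangulated subcategory of $D_Z(X)$. By (B)
for smaller subsets, it contains every object with zero stalk at $x$. Let
$F\in D_Z(X)$. Local admissibility of $x$ and \eqref{restr} give
$G\in D_Z(Y)$ with $(\pi_*G)_x\cong F_x$. By \eqref{restr} again, $\pi_*G$
and $F$ are connected by a pair of morphisms in $D_Z(X)$ whose cones have
zero stalk at $x$. Hence $F\in\mathcal I$.
\end{proof}

\begin{proof}[Proof of the Theorem]
The empty set is admissible. By Proposition \ref{step} and Noetherian
induction, so is every closed subset of $X$. Proposition \ref{ff} for $Z=X$
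gives the first assertion. The second follows from Propositions
\ref{filtered} and \ref{two}.
\end{proof}

\section{Log canonical singularities}\label{lc}

In this section varieties are defined over an algebraically closed field of
characteristic zero, and we use the terminology of \cite{KM}. A normal
variety $X$ is {\it of log canonical type near $x$} if there are an open
neighborhood $U$ of $x$ and an effective $\Q$-divisor $\Delta$ on $U$ such
that $(U,\Delta)$ is log canonical (lc).

\begin{Thm}\label{BOthm}
Let $X$ be a variety with rational singularities, and $\pi:Y\to X$ a
resolution. Assume that $X$ is of log canonical type near every point $x$
with $\dim\pi^{-1}(x)\ge3$. Then $\pi_*$ induces an equivalence
$D(Y)/\K\cong D(X)$.
\end{Thm}

We will use three known results.

\smallskip
(a) (\cite[Theorem 1.1]{Bi}, \cite[Theorem 1.6]{HX}.) Let $W_0\to X$ be a
projective birational morphism of normal quasi-projective varieties. Let
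$(W_0,\Theta+A)$ be a $\Q$-factorial dlt pair, where $\Theta$ and $A$ are
effective $\Q$-divisors and $K_{W_0}+\Theta+A\sim_\Q0$ over $X$. Then
$(W_0,\Theta)$ has a good minimal model over $X$, and hence a log canonical
model over $X$.

(b) (\cite[Theorem 1.7]{Fu}.) Let $(W,\Theta)$ be lc, $\mu:W\to X$ a
projective morphism, and $L$ a $\Q$-Cartier Weil divisor such that
$L-(K_W+\Theta)$ is $\mu$-ample. Then $R^i\mu_*\O_W(L)=0$ for $i>0$.

(c) (\cite[Theorem 1.2]{AH}.) Let $(W,\Theta)$ be lc, and $f:W^+\to W$ a
resolution. For $i>0$, every associated point of $R^if_*\O_{W^+}$ is the
generic point of an lc center of $(W,\Theta)$.

\subsection{A blow-up with one exceptional divisor}
The next construction is the log canonical version of the extraction of a
Koll\'ar component (see \cite[Lemma 1]{Xu} for klt singularities). It is a
standard consequence of (a). We include the proof because we need it at
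points which are not closed.

\begin{Prop}\label{blowup}
Let $X$ be of log canonical type near a point $x$ of codimension at least
two, and let $V$ be the closure of $x$. After shrinking $X$ around $x$,
there exist a projective birational morphism $\mu:W\to X$ with $W$ normal,
a prime divisor $S\subset W$, and an effective $\Q$-divisor $\Theta$ on $W$
such that

i) $-S$ is $\Q$-Cartier and $\mu$-ample;

ii) $S=\mu^{-1}(V)$ as sets, and $\mu$ is an isomorphism over
$X\setminus V$;

iii) $(W,\Theta+S)$ is lc, and $K_W+\Theta+S\sim_\Q0$ over $X$.
\end{Prop}

\begin{proof}
We may assume that $X$ is affine and that $(X,\Delta)$ is lc. Let $\fb$ be
the ideal of $V$, and let $X'\to X$ be a projective log resolution of
$(X,\Delta)$ and $\fb$. Write $\fb\O_{X'}=\O(-\sum d_iE_i)$ with $d_i>0$.
Shrinking $X$, we may assume that every $E_i$ has center $V$.

Let $e_i\ge0$ be the log discrepancy of $E_i$ for $(X,\Delta)$. Put
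$c=\min e_i/d_i$, and let $E$ be one of the $E_i$ attaining the minimum.
Choose an integer $l>c$, and let $H_1,\dots,H_l$ be the divisors of general
linear combinations of generators of $\fb$. Put
$$
B=\Delta+\frac cl\,(H_1+\dots+H_l).
$$
By Bertini's theorem $X'$ is a log resolution of $(X,B)$. This pair is lc,
and $E$ has log discrepancy zero for it.

Let $\mu_0:W_0\to X$ be a $\Q$-factorial dlt modification of $(X,B)$ on
which $E$ is a divisor, and write $K_{W_0}+B_0=\mu_0^*(K_X+B)$. Such a
modification exists (see \cite[\S1.4]{Ko}): it is obtained from $X'$ by a
minimal model program that contracts only exceptional divisors of positive
log discrepancy.

The coefficient of $E$ in $B_0$ is one. By (a), the pair $(W_0,B_0-E)$ has
a log canonical model $\mu:W\to X$. Let $\Theta$ and $S$ be the
push-forwards of $B_0-E$ and $E$ to $W$. Then
$K_W+\Theta+S=\mu^*(K_X+B)$, which gives (iii). Since $K_W+\Theta$ is
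$\mu$-ample, (i) follows. For sufficiently divisible $n>0$ the nonderived
direct images of $\O_W(-nS)$ and $\O_{W_0}(-nE)$ on $X$ agree. The latter
is a proper ideal, so $S\ne0$. Thus $S$ is a prime divisor with $\mu(S)=V$.

A curve contracted by $\mu$ has negative intersection with $S$, so it lies
in $S$. As $X$ is normal and the fibers of $\mu$ are connected, this gives
(ii).
\end{proof}

\subsection{Vanishing of higher direct images}
We keep the notation of Proposition \ref{blowup}. Let $f:\Yt\to W$ be a
resolution such that the $\Q$-divisor $f^*S$ has simple normal crossing
support. Put
$$
\F^n=\O_\Yt(-\lceil nf^*S\rceil),\qquad n\ge0.
$$

\begin{Prop}\label{acyclic}
If $X$ has rational singularities, then the restriction of $(\F^n)$ to
$\Yt_x$ is an acyclic filtration.
\end{Prop}

\begin{proof}
We first show that
\begin{equation}\label{push}
f_*\F^n\cong\O_W(-nS),\qquad n\ge0,
\end{equation}
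where $f_*$ is the derived direct image. We use a cyclic cover, as in the
proof of \cite[Corollary 5.25]{KM}. The claim is local on $W$, so we may
assume that $rS$ is the divisor of a function $h$ for some $r>0$. By the
projection formula it is enough to treat $0\le n<r$.

Adjoin an $r$-th root of $h^{-1}$ to $W$ and to $\Yt$, and normalize. We
get finite covers, possibly disconnected,
$$
W'=\Spec_W\bigoplus_{n=0}^{r-1}\O_W(-nS),\qquad
Y'=\Spec_\Yt\bigoplus_{n=0}^{r-1}\F^n,
$$
and a proper birational morphism $f':Y'\to W'$. The divisor of $h$ on $\Yt$
has simple normal crossing support. So $Y'$ has quotient singularities, and
these are rational (see \cite[\S3]{EV}).

The cover $p:W'\to W$ is \'etale wherever $S$ is Cartier. In particular, it
is \'etale in codimension one and over $W\setminus S$. By
\cite[Proposition 5.20]{KM} the pair $(W',p^*\Theta+p^*S)$ is lc. Since
$p^*S$ is effective and $\Q$-Cartier, $(W',p^*\Theta)$ is lc and none of
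its lc centers is contained in $p^{-1}(S)$.

The complement of $p^{-1}(S)$ in $W'$ is \'etale over $X\setminus V$, so it
has rational singularities. Thus the higher direct images of the structure
sheaf of a resolution of $W'$ are supported on $p^{-1}(S)$. By (c) they
have no associated points, so they vanish. Hence $W'$ has rational
singularities, and $f'_*\O_{Y'}=\O_{W'}$. Decomposing this isomorphism
under the group of $r$-th roots of unity, we obtain \eqref{push}.

We now check the conditions of \ref{setup}. The inclusion
$\F^i\F^j\subset\F^{i+j}$ follows from
$\lceil s\rceil+\lceil t\rceil\ge\lceil s+t\rceil$.

For $n=0$, condition (1) holds because $X$ has rational singularities. For
$n\ge1$ the divisor $-nS-(K_W+\Theta+S)$ is $\mu$-ample. So (b) gives
$R^i\mu_*\O_W(-nS)=0$ for $i>0$, and (1) follows from \eqref{push}.

By \eqref{push}, $\fa_n$ is the stalk at $x$ of $R^0\mu_*\O_W(-nS)$. For
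$n=1$ this sheaf is the ideal of $V$, so $\fa_1=\m$. The algebra
$\bigoplus_{n\ge0}\fa_n$ is finitely generated because $-S$ is
$\Q$-Cartier and $\mu$-ample. This is (2).

Finally, if $rS$ is Cartier, then $\F^{rn}=(\F^r)^n$. By Proposition
\ref{blowup}(ii), the zero set of $\F^r$ on $\Yt_x$ is the whole closed
fiber. Hence a power of $\F^r$ is contained in $\m\O_{\Yt_x}$, which gives
(3).
\end{proof}

\subsection{The localization conjecture}

\begin{proof}[Proof of Theorem \ref{BOthm}]
By Theorem \ref{general} it suffices to show that each $x\in X$ is locally
admissible. If $\dim\pi^{-1}(x)\le2$, this is Proposition \ref{two}.

Otherwise $x$ has codimension at least four, and $X$ is of log canonical
type near $x$. Shrink $X$ and choose $W$ and $S$ as in Proposition
\ref{blowup}. By Hironaka's theorem there is a smooth variety $\Yt$ with
proper birational morphisms $g:\Yt\to Y$ and $f:\Yt\to W$ over $X$, such
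that $f^*S$ has simple normal crossing support. By Propositions
\ref{acyclic} and \ref{filtered}, $x$ is locally admissible for $\pi g$.
Since $Y$ is smooth, $g_*\O_\Yt=\O_Y$. Lemma \ref{descent}, applied over
$\O_{X,x}$, shows that $x$ is locally admissible for $\pi$.
\end{proof}

\begin{Cor}\label{cases}
The localization conjecture holds for every resolution of $X$ in each of
the following cases:

i) $(X,\Delta)$ is klt for some $\Delta$;

ii) $X$ has rational Gorenstein singularities;

iii) $X$ has rational log canonical singularities;

iv) $X$ has rational singularities and $\dim X\le3$.
\end{Cor}

\begin{proof}
Klt singularities are rational, and rational Gorenstein singularities are
canonical \cite[Theorem 5.22 and Corollary 5.24]{KM}. So Theorem
\ref{BOthm} applies in the first three cases. In the last case all fibers
have dimension at most two.
\end{proof}

\begin{Cor}
Let $\rho:X'\to X$ be a proper birational morphism of varieties with
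rational singularities of log canonical type. Then
$\rho_*:D(X')\to D(X)$ is a Verdier localization.
\end{Cor}

\begin{proof}
Choose a resolution $Y\to X'$. By Theorem \ref{BOthm}, $D(X')$ and $D(X)$
are the quotients of $D(Y)$ by two nested thick subcategories, and $\rho_*$
is the natural functor between them.
\end{proof}

\begin{Cor}
Under the assumptions of Theorem \ref{BOthm}, the kernel $\K$ is generated
by one object as a thick subcategory.
\end{Cor}

\begin{proof}
We work with DG enhancements up to Morita equivalence. By the main theorem
of \cite{Ef}, $D(Y)$ and $D(X)$ are homotopically finitely presented, i.e.\
compact in the $\infty$-category of DG categories. By Theorem \ref{BOthm},
$D(X)$ is the filtered colimit of the quotients $D(Y)/\langle K\rangle$,
where $\langle K\rangle$ is the thick subcategory generated by an object
$K\in\K$.

Compactness of $D(X)$ gives a section $D(X)\to D(Y)/\langle K\rangle$ of
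the projection for some $K$. By compactness of $D(Y)$, after enlarging $K$
the composite of this section with $\pi_*$ is isomorphic to the quotient
functor. The quotient functor then kills $\K$, so $\K=\langle K\rangle$.
\end{proof}

\begin{Rem}
Log canonicity was used only to construct an acyclic filtration. For a
general rational singularity the higher cohomology of a filtration such as
$(\F^n)$ need not vanish for small $n>0$ by any theorem known to us, and we
do not know whether some other filtration can take its place.
\end{Rem}

\begin{thebibliography}{BKS}

\bibitem[AH]{AH} V.~Alexeev, C.~Hacon, \emph{Non-rational centers of log
canonical singularities}, J. Algebra 369 (2012), 1--15.

\bibitem[BP]{BP} R.~Bezrukavnikov, L.~Positselski, \emph{On semi-infinite
cohomology of finite-dimensional graded algebras}, Compos. Math. 146
(2010), 480--496.

\bibitem[Bi]{Bi} C.~Birkar, \emph{Existence of log canonical flips and a
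special LMMP}, Publ. Math. IH\'ES 115 (2012), 325--368.

\bibitem[BKS]{BKS} A.~Bondal, M.~Kapranov, V.~Schechtman, \emph{Perverse
schobers and birational geometry}, Selecta Math. 24 (2018), 85--143.

\bibitem[BO]{BO} A.~Bondal, D.~Orlov, \emph{Derived categories of coherent
sheaves}, Proceedings of the ICM (Beijing, 2002), Vol.~II, 47--56.

\bibitem[Br]{Br} T.~Bridgeland, \emph{Flops and derived categories},
Invent. Math. 147 (2002), 613--632.

\bibitem[Ef]{Ef} A.~Efimov, \emph{On the homotopy finiteness of DG
categories}, J. Eur. Math. Soc. 22 (2020), 2879--2942.

\bibitem[EV]{EV} H.~Esnault, E.~Viehweg, \emph{Lectures on vanishing
theorems}, DMV Seminar 20, Birkh\"auser, 1992.

\bibitem[Fu]{Fu} O.~Fujino, \emph{Fundamental theorems for semi log
canonical pairs}, Algebr. Geom. 1 (2014), 194--228.

\bibitem[HX]{HX} C.~Hacon, C.~Xu, \emph{Existence of log canonical
closures}, Invent. Math. 192 (2013), 161--195.

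\bibitem[H]{H} R.~Hartshorne, \emph{Residues and duality}, with an appendix
by P.~Deligne, Lecture Notes in Math. 20, Springer, 1966.

\bibitem[Ko]{Ko} J.~Koll\'ar, \emph{Singularities of the minimal model
program}, Cambridge Tracts in Math. 200, 2013.

\bibitem[KM]{KM} J.~Koll\'ar, S.~Mori, \emph{Birational geometry of
algebraic varieties}, Cambridge Tracts in Math. 134, 1998.

\bibitem[KS]{KS} A.~Kuznetsov, E.~Shinder, \emph{Categorical absorptions of
singularities and degenerations}, \'Epijournal G\'eom. Alg\'ebrique,
special volume in honour of C.~Voisin.

\bibitem[MS]{MS} M.~Mauri, E.~Shinder, \emph{Homological Bondal--Orlov
localization conjecture for rational singularities}, Forum Math. Sigma 11
(2023), e66.

\bibitem[Mi]{Mi} J.-I.~Miyachi, \emph{Localization of triangulated
categories and derived categories}, J. Algebra 141 (1991), 463--483.

\bibitem[PS]{PS} N.~Pavic, E.~Shinder, \emph{K-theory and the singularity
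category of quotient singularities}, Ann. K-Theory 6 (2021), 381--424.

\bibitem[VdB]{VdB} M.~Van den Bergh, \emph{Three-dimensional flops and
noncommutative rings}, Duke Math. J. 122 (2004), 423--455.

\bibitem[Xu]{Xu} C.~Xu, \emph{Finiteness of algebraic fundamental groups},
Compos. Math. 150 (2014), 409--414.

\end{thebibliography}

\end{document}
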